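\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Polynomial escape times on flat tori]{Polynomial escape times for
the cubic Schr\"odinger equation on all flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small solutions of the cubic Schr\"odinger equation on a flat
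two-dimensional torus exchange energy along rectangles in the lattice of
frequencies. Most lattices contain no rectangle at all. We show that,
nevertheless, the zero solution is unstable in polynomial time on every flat
torus. For $s>1$ and any factor $\mu$, some solution of size $\delta$ in
$H^s$ reaches the size $\mu\delta$ within a time $O(\delta^{-\alpha})$, where
$\alpha$ depends on $s$ only. The proof combines a construction of almost
rectangular configurations in an arbitrary planar lattice with a normal form
argument, in which auxiliary modes of low frequency restore exact resonance.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a lattice in the Euclidean plane. The series
$\varphi=\sum_{n\in L}\varphi_n e^{\ii(n,x)}$ are the functions on a flat
torus, and every flat two-dimensional torus arises in this way. We consider
the defocusing cubic Schr\"odinger equation
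\begin{equation}\label{eq:nls}
  \ii\,\partial_t\varphi+\Delta\varphi=|\varphi|^2\varphi ,
\end{equation}
whose smooth solutions exist for all times; compare \cite{BGT}. The
conservation laws control the Sobolev norm
$\|\varphi\|_s^2=\sum_n(1+|n|^2)^s|\varphi_n|^2$ for $s=1$. For $s>1$, which
we assume throughout, a growth of this norm means that energy has moved to
high frequencies. The question of how far this can go was emphasised by
Bourgain \cite{Bourgain}. We study the \emph{escape time}
\[
  T_L(\delta,\mu):=\inf\bigl\{T>0 \bigm| \|\varphi(0)\|_s\le\delta
  \text{ and }\|\varphi(T)\|_s\ge\mu\delta
  \text{ for some smooth solution }\varphi\bigr\},
\]
where $0<\delta\le1$, $\mu\ge2$ and $\inf\varnothing=\infty$. Since $H^s$ is
an algebra, $T_L(\delta,\mu)\gg\delta^{-2}$.

For the square lattice, Colliander, Keel, Staffilani, Takaoka and Tao
\cite{CKSTT} proved that the escape time is always finite. Guardia and
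Kaloshin \cite{GK} gave estimates for it, and a recent preprint of Chen
\cite{Chen} constructs solutions with unbounded norm. The mechanism of
\cite{CKSTT} needs many resonant quadruples of frequencies, and these are
precisely the rectangles in $L$.

Much less is known for other lattices. In a rectangular lattice with
irrational squared aspect ratio, all rectangles are parallel to the axes, and
Staffilani and Wilson \cite{SW} observed that this blocks the mechanism.
Giuliani and Guardia \cite{GG} recovered it by rational approximation. For
almost every aspect ratio, they obtain growth by an arbitrary factor, without
smallness of the initial norm. Their result for small data covers a set of
aspect ratios of measure zero and Hausdorff dimension $1/(1+s)$.

A typical lattice contains no rectangle. Under a Diophantine condition that
holds for almost all lattices, Bernier and Camps \cite{BC} showed that
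\emph{most} data of size $\delta$ remain of this size for a time
$\delta^{-r}$, provided that $s$ is large in terms of $r$. In the
introduction of \cite{BC}, they express the expectation that the stability of
\emph{all} small data breaks down after a polynomial time. To our knowledge,
the literature does not even show that $T_L(\delta,\mu)$ is always finite for
these lattices.

We confirm this expectation for every planar lattice and every $s>1$. Our main
result, Theorem~\ref{thm:main}, states that
\[
   T_L(\delta,\mu)\le C(L,s,\mu)\,\delta^{-\alpha(s)}\qquad(0<\delta\le1).
\]
In particular, the theorem of \cite{CKSTT} holds on every flat torus of
dimension at least two.

The overall strategy, with a finite model system on a generic set of
frequencies, is that of \cite{CKSTT}, and the use of almost resonant
quadruples comes from \cite{GG}. The difficulty is one of precision. A mode
of frequency $R$ has amplitude $O(R^{-s})$, so a rectangle of size $R$ has to
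be resonant up to an error of order $R^{-2s}$. In a general lattice, we only
achieve $R^{-\kappa}$ with a small $\kappa>0$. We cancel the remaining error
by the frequency shifts that a few auxiliary modes produce in certain strips
of the plane. The use of amplitudes as parameters is familiar from the theory
of stability \cite{KP,BFG,BC}, and generic choices of sites from \cite{PP}.
Growth on a quasiperiodic background was studied, for the square lattice, in
\cite{GHHMP}.

The paper is organised as follows. Section~\ref{sec:tools} provides the
necessary facts on lattices, chains of rectangles and normal forms.
Section~\ref{sec:rat} treats the easy case of a lattice that is rational, or
very close to a rational one. The general case occupies
Section~\ref{sec:gen}. There, we choose the auxiliary modes, construct almost
rectangular chains, analyse their resonances, and then prove the theorem. Two
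appendices contain an equidistribution estimate and the analysis of the model
system.

\section{Tools from planar lattices and normal forms}\label{sec:tools}

Implied constants may depend on $s$, $L$, $\mu$ and on objects that are fixed
in terms of them. They never depend on $\delta$ or on the large parameters
$R$ and $Y$. The letter $r$ denotes an integer $r\ge3$ that depends only on
$s$ and is specified in Section~\ref{sec:gen}. For an integer vector $\ell$,
we write $|\ell|=\sum|\ell_i|$ and $\langle\ell\rangle=\sum\ell_i$. The unit
vectors are denoted by $\mathbf e_i$.

\subsection{Orthogonal lattice vectors}\label{sub:axes}

A lattice is \emph{rational} if its Gram matrix is proportional to a rational
matrix. We call a non-zero vector of $L$ an \emph{axis} if it is orthogonal
to a non-zero vector of $L$. By \cite[Prop.~1]{BSZ}, see also \cite{Kuehn}, a
non-rational lattice with an axis has exactly one pair $\pm e,\pm e'$ of
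orthogonal primitive vectors. They span its basic rectangular sublattice
$L_\perp=\ZZ e+\ZZ e'$.

A solution with frequencies in a sublattice $L'$ is also a solution for $L$,
so $T_L\le T_{L'}$. For $L'=\ZZ(e+e')+\ZZ Ne'$, one has
$L'_\perp=NL_\perp$. Hence, if a non-rational lattice $L$ has an axis, we may
assume that $L/L_\perp$ is cyclic of any prescribed order $N$.

The following is an approximate version of the uniqueness of $\pm e,\pm e'$.

\begin{lemma}\label{lem:dich}
Let $\cG\subset L$ be a finite set of pairwise non-parallel vectors, and let
$q\ge1$. For every large $Y_0$, one of the following statements holds.
\begin{enumerate}
\item[(i)] There is a $Y\in[Y_0,Y_0^q]$ such that all but at most two
$g\in\cG$ satisfy
\begin{equation}\label{eq:dioph}
  |(d,g)|\ge Y^{-3}\quad\text{for all } d\in L \text{ with } 0<|d|\le Y .
\end{equation}
\item[(ii)] There is an integer-valued symmetric bilinear form $B_0$ on $L$,
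with coefficients $O(Y_0^2)$, such that a real multiple of $B_0$ differs from
the inner product by a form with coefficients $O(Y_0^{2-2q})$.
\end{enumerate}
\end{lemma}

\begin{proof}
View the inner product as a linear form $B$ on $\Sym^2L\simeq\ZZ^3$, and
suppose that (i) fails. For each $Y=2^iY_0\le Y_0^q$, there are three
non-zero products $t=d\cdot g$, with distinct $g$, such that $|t|\ll Y$ and
$|B(t)|<Y^{-3}$. A quadratic polynomial has only two linear factors, so two
of these products, say $t_Y$ and $t'_Y$, are independent.

Any three of $t_Y,t'_Y,t_{2Y},t'_{2Y}$ have an integer determinant of size
$O(1/Y)$, which must vanish. So, the plane spanned by $t_Y,t'_Y$ does not
depend on $Y$. Express $t_{Y_0}$ and $t'_{Y_0}$ through the last pair, for
which $Y\asymp Y_0^q$. By Cramer's rule, the coefficients are $O(Y_0Y)$,
whence $B(t_{Y_0}),B(t'_{Y_0})\ll Y_0^{1-2q}$. The vector product
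$B_0=t_{Y_0}\times t'_{Y_0}$ satisfies $1\le|B_0|\ll Y_0^2$ and
$|B\times B_0|\ll Y_0^{2-2q}$, which gives (ii).
\end{proof}

\subsection{Chains of rectangles}

A \emph{chain} of length $J$ consists of points $n_1,\dots,n_{J+1}$ and
vectors $v_1,\dots,v_J$ in $\RR^2\simeq\CC$. We put
\[
  u_j=n_{j+1}-n_j,\qquad m_j=n_{j+1}+v_j,\qquad m'_j=n_j+v_j ,
\]
and denote by $S$ the family of the $3J+1$ \emph{vertices} $n_j,m_j,m'_j$.
The $j$-th \emph{defect} is
\[
  \Omega_j=|n_j|^2+|m_j|^2-|n_{j+1}|^2-|m'_j|^2=2(u_j,v_j).
\]
A \emph{relation} is an element of $\ZZ^S$ that is an integer combination of
the vectors
$\mathbf e_{n_j}+\mathbf e_{m_j}-\mathbf e_{n_{j+1}}-\mathbf e_{m'_j}$.
A \emph{shape} is a chain with $v_j=\lambda_j\ii u_j$ and $\lambda_j\in\RR$,
so that its defects vanish. Shapes are parametrised by $\RR^{3J+2}$, and we
use capital letters for their points and vectors.

\begin{lemma}\label{lem:generic}
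Suppose that $\ell\in\ZZ^S$ satisfies
$\bigl|\sum\ell_PP\bigr|^2=\sum\ell_P|P|^2$ for all shapes. Then, $\ell$ is a
relation, or the sum of a relation and a unit vector.
\end{lemma}

\begin{proof}
Each vertex is formally a sum of some of the generators $N_1,U_j,V_j$. Write
$\sum\ell_PP=\sum_Xc_XX$, with $X$ running through the generators. The
vertices $N_j,M'_j$ form a basis of the free group on the generators, so the
kernel of $\ell\mapsto c$ consists of the relations.

By continuity, the identity persists when all generators but two are zero and
the remaining two, $X$ and $X'$, are arbitrary, unless
$\{X,X'\}=\{U_j,V_j\}$. With this exception, $c_Xc_{X'}$ is therefore the sum
of $\ell_P$ over the vertices that contain both $X$ and $X'$. For $X=X'$, we
get $c_X\in\{0,1\}$. Now, let $X'\in\{U_j,V_j\}$ and $i<j$. Every vertex that
contains $X'$ contains $N_1$ and $U_i$, but not $V_i$. So, $c_{X'}=1$ implies
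$c_{N_1}=c_{U_i}=1$ and $c_{V_i}=0$. Thus $\sum c_XX$ is zero or a vertex.
\end{proof}

Fix $J\ge2$ such that
\begin{equation}\label{eq:J}
   2^{-s-4}J^{s/2}(J+2)^{-1/2}>\mu .
\end{equation}
The spiral $N_1=1$, $N_{j+1}=N_j+\ii N_j/|N_j|$, $V_j=-N_j$ is a shape with
$|N_j|=\sqrt j$, $|M_j|=1$ and $M'_j=0$. We remove finitely many proper
algebraic subsets from a small neighbourhood of it, and obtain a non-empty
open set $\cU$ of shapes with the following properties.
\begin{enumerate}
\item[(U1)] $|N_1|,|N_2|,|M_j|,|M'_j|<2$ and $|N_{J+1}|>\sqrt J$.
\item[(U2)] The vertices are distinct and non-zero, $N_j$ and $N_{j+1}$ are
independent, and $V_j$, $(N_j,U_j)$ and $(N_{j+1},U_j)$ are non-zero.
\item[(U3)] If $|\ell|\le2r$ and $|\sum\ell_PP|^2=\sum\ell_P|P|^2$, then
$\ell$ is as in the conclusion of Lemma~\ref{lem:generic}.
\end{enumerate}
We say that chains in $L$ have \emph{scale $R$} if, after division by $R$,
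they lie within $o(1)$ of a fixed compact set $\cK\subset\cU$ as
$R\to\infty$. For such chains and large $R$, the conclusion of (U3) follows
already from $|\sum\ell_pp|^2-\sum\ell_p|p|^2=O(R)$.

\subsection{The normal form and the model system}

Eq.~\eqref{eq:nls} reads
$\ii\dot\varphi_n=|n|^2\varphi_n+\partial H_4/\partial\bar\varphi_n$, where
\[
  H_4=\frac12\sum_{n_1+n_2=n_3+n_4}
  \varphi_{n_1}\varphi_{n_2}\bar\varphi_{n_3}\bar\varphi_{n_4}.
\]
All monomials below have the form
$\psi_{n_1}\cdots\psi_{n_q}\bar\psi_{n'_1}\cdots\bar\psi_{n'_q}$ with
$\sum n_i=\sum n'_i$. The \emph{exponent} of such a monomial is
$\nu=\sum\mathbf e_{n_i}-\sum\mathbf e_{n'_i}$, and its \emph{divisor} is
$\Omega=\sum_n\nu_n|n|^2$. Given $0<\gamma<1$, we call the monomial
\emph{resonant} if $|\Omega|<\gamma$. We write $I_n=|\psi_n|^2$.

\begin{lemma}\label{lem:nf}
There is a canonical transformation $\varphi=\Phi(\psi)$ near the origin of
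$\ell^1(L)$ that preserves smoothness, changes $\|\cdot\|_{\ell^1}$ and
$\|\cdot\|_s$ by at most a factor $2$, and turns \eqref{eq:nls} into
\[
  \ii\dot\psi_n=|n|^2\psi_n+\frac{\partial Z}{\partial\bar\psi_n}
  +\mathcal R_n,\qquad
  \|\mathcal R\|_{\ell^1}\ll\|\psi\|_{\ell^1}^{2r+1}.
\]
Here, $Z=Z_4+Z_6+\dots+Z_{2r}$ is real, has bounded coefficients and consists
of resonant monomials, and $Z_4$ is the resonant part of $H_4$. The part of
$Z_6$ with exponent zero is
\begin{equation}\label{eq:Z6}
  -\sum\frac{|c|^2}{\Omega}\sum_n\nu_n
  \frac{\partial|\mathfrak m|^2}{\partial I_n},
\end{equation}
summed over the conjugate pairs of non-resonant terms $c\,\mathfrak m$ of
$H_4$.
\end{lemma}

\begin{proof}
This is the usual Birkhoff construction; compare \cite[Sec.~3]{GG} for its
first step. If $P$ has degree $2q$ and bounded coefficients, Young's
inequality gives $\|\nabla P\|_{\ell^1}\ll\|\psi\|_{\ell^1}^{2q-1}$ and
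$\|\nabla P\|_{s'}\ll\|\psi\|_{\ell^1}^{2q-2}\|\psi\|_{s'}$ for all $s'\ge0$.
The Poisson bracket of two such polynomials has bounded coefficients, because
the contracted index is determined by the others.

In the degrees $4,\dots,2r$, we successively remove the non-resonant terms by
the time-one flow of a polynomial $\chi_{2q}$. Its coefficients are bounded,
since we only divide by numbers $|\Omega|\ge\gamma$. The estimates follow
from the bounds above and Taylor's formula. Finally, $Z_6$ is the resonant
part of $\{Z_4,\chi_4\}+\frac12\{H_4-Z_4,\chi_4\}$. A bracket of two
monomials has exponent zero only if their exponents are opposite. As a
non-resonant quartic monomial is determined by its exponent, only conjugate
pairs contribute, and they give \eqref{eq:Z6}.
\end{proof}

A relation that involves two or more rectangles has $|\ell|>4$. So, the terms
of $H_4$ with indices in $S$ whose exponent is a relation add up to
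\[
  Z_S=\Bigl(\sum_{p\in S}I_p\Bigr)^2-\frac12\sum_{p\in S}I_p^2
  +4\sum_{j=1}^J\RE\bigl(\psi_{n_j}\psi_{m_j}
  \bar\psi_{n_{j+1}}\bar\psi_{m'_j}\bigr).
\]
The \emph{model system} $\ii\dot\beta_p=\partial Z_S/\partial\bar\beta_p$
depends on $J$ only. In Appendix~\ref{app:model}, we prove the following.

\begin{prop}\label{prop:model}
The model system has a solution with $\sum|\beta_p|^2\le J+2$ such that
$\beta_{n_j}(0)=0$ for $j\ge3$, and $|\beta_{n_{J+1}}(T_0)|^2=\frac12$ for
some $T_0>0$.
\end{prop}

For a chain of scale $R$, we put
\begin{equation}\label{eq:a}
  a=2^{-s-2}(J+2)^{-1/2}\,\delta R^{-s},\qquad T=T_0\,a^{-2}.
\end{equation}
By (U1), $\|a\beta(0)\|_s\le\delta/4$ for large $R$. So, if
$\|\psi(0)-a\beta(0)\|_s=o(\delta)$, then $\|\varphi(0)\|_s\le\delta$. On the
other hand, (U1) and \eqref{eq:J} give the implication
\begin{equation}\label{eq:goal}
  |\psi_{n_{J+1}}(T)|\ge a/2\quad\Longrightarrow\quad
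  \|\varphi(T)\|_s>\mu\delta .
\end{equation}

\section{Nearly rational lattices}\label{sec:rat}

Suppose that alternative (ii) of Lemma~\ref{lem:dich} holds with $q=3s+9$.
For a rational lattice, this is the case for all large $Y_0$.

Fix a shape in $\cU$ with all $N_j\in\QQ L$. Choose an integer
$R\in[Y_0^3,2Y_0^3]$ such that the points $n_j=RN_j$ lie in $L$. The line
$B_0(U_j,\cdot)=0$ contains lattice points at spacing $O(Y_0^2)$, and its
direction tends to that of $V_j$. Hence, it contains a lattice point
$v_j=RV_j+o(R)$. This gives a chain of scale $R$ with
$\Omega_j\ll R^2Y_0^{2-2q}\ll R^{-2s-3}$.

\begin{prop}\label{prop:rat}
In this situation, if $Y_0$ is large and $R^{-1}\le\delta\le1$, then
$T_L(\delta,\mu)\ll\delta^{-2}R^{2s}$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:nf} with $\gamma=\frac12$. By (U3), a resonant quartic
monomial with at least three indices in $S$ has all of them in $S$, and its
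exponent is a relation. So, the flow of $Z_4$ preserves $\CC^S$, and it
induces the model system there.

Let $\psi(0)=a\beta(0)$, and let $D(t)$ be the $\ell^1$-distance between
$(e^{\ii|n|^2t}\psi_n(t))_n$ and $a\beta(a^2t)$. As long as $D\le a$, we have
\[
  D(t)\ll\int_0^t\bigl(a^2D(t')+a^5+a^3t'\max_j|\Omega_j|\bigr)\,dt' .
\]
Since $\Omega_j=o(a^2)$, Gronwall's lemma gives $D=o(a)$ on $[0,T]$, and
\eqref{eq:goal} applies.
\end{proof}

\section{The general case}\label{sec:gen}

Let now $L$ be non-rational. If it has an axis, we assume that $L/L_\perp$ is
cyclic of order $J+2$, as explained in Section~\ref{sub:axes}. With the
absolute constant $\kappa\in(0,1)$ from Proposition~\ref{prop:chain} below, we
put
\begin{equation}\label{eq:const}
  \theta=\min\Bigl(\frac\kappa5,\frac{s-1}2\Bigr),\qquad b=\frac{3s}{s-1},
  \qquad\text{and fix } r \text{ with } 2r\theta\ge(s+1)(b+3).
\end{equation}

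\subsection{Auxiliary modes}

We use a set $\Pi=\{k_0,k_1,\dots,k_{J+1}\}\subset L$ with $k_0=0$, which
does not depend on $R$. For $\ell\in\ZZ^\Pi$, put
\[
  K(\ell)=\sum_i\ell_ik_i,\qquad E(\ell)=\sum_i\ell_i|k_i|^2 .
\]
We abbreviate these by $K,E$, and by $K',E'$ for a second vector $\ell'$. The
vectors $K(\ell)$ with $\langle\ell\rangle=0$ and $0<|\ell|\le4r$ are called
\emph{shifts}.

\begin{lemma}\label{lem:aux}
One can choose $\Pi$ such that $N_j\perp k_j$ for $1\le j\le J+1$ holds for
some shape in $\cU$, and such that the following is true for $|\ell|\le4r$.
\begin{enumerate}
\item[(a)] No shift is zero or an axis. For $i\ne i'$ and $j\ge1$, the vector
$k_i-k_{i'}$ is parallel to $k_j$ only if $\{i,i'\}=\{0,j\}$.
\item[(b)] If $\langle\ell\rangle=1$ and $|K|^2=E$, then $\ell$ is a unit
vector.
\item[(c)] If $\langle\ell\rangle=2$, and $n,n'\in L$ satisfy $n+n'=K$ and
$|n|^2+|n'|^2=E$, then $n,n'\in\Pi$.
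\end{enumerate}
\end{lemma}

\begin{proof}
The first requirement defines a non-empty open cone of tuples
$(k_1,\dots,k_{J+1})$. Since the axes lie on at most two lines, (a) and (b)
exclude finitely many proper algebraic subsets. It thus suffices to guarantee
(c) by compatible congruences. Note that the equations in (c) imply
$|n-n'|^2=2E-|K|^2$.

First, let $\ell=(1+t)\mathbf e_i+(1-t)\mathbf e_{i'}$ with $i\ne i'$. Then,
$|n-n'|^2=(1-t^2)|k_i-k_{i'}|^2$, and only $t=0$ needs attention. In this
case, $n-k_i$ and $n'-k_i$ are orthogonal and have the sum $k_{i'}-k_i$.
Either one of them is zero, as desired, or $L$ has an axis and
$k_{i'}-k_i\in L_\perp$. We exclude the latter by placing the $k_i$ in
distinct classes of $L/L_\perp$, which is a congruence condition modulo
$J+2$.

Next, let $\ell$ have at least three non-zero entries. As $L$ is not
rational, the kernel of the inner product on $\Sym^2L$ has the form
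$\ZZ t_0$, possibly with $t_0=0$. A solution of the equations in (c) gives
\[
   (n-n')^2-2\sum\ell_ik_i^2+K^2\in\ZZ t_0 .
\]
There are infinitely many primes $p$ for which the binary form $t_0$ has a
non-trivial zero, that is, for which some surjective homomorphism
$\xi\colon L\to\mathbb F_p$ annihilates $t_0$. For these, we obtain
$\xi(n-n')^2=f\bigl(\xi(k_0),\dots,\xi(k_{J+1})\bigr)$, where
$f(y)=2\sum\ell_iy_i^2-(\sum\ell_iy_i)^2$. For large $p$, the form $f$ has
rank at least $2$, so it takes a non-square value. Since
$\langle\ell\rangle=2$, it is invariant under a common translation of the
$y_i$, and this value is attained at a point with $y_0=0$. The congruences
$\xi(k_i)=y_i$ then exclude all solutions. We use a different large prime for
each $\ell$.
\end{proof}

Let $\cU'$ be the set of shapes in $\cU$ with $N_j\perp k_j$ for all $j$, and
such that no $M_j$ or $M'_j$ is parallel or orthogonal to a shift. It is open
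in the space of shapes with $N_j\perp k_j$. It is also non-empty since, by
(U2), $M_j$ and $M'_j$ move on lines that miss the origin when $\lambda_j$
varies. By (a), no $N_j$ is parallel to a lattice vector. So, no vertex of a
shape in $\cU'$ is parallel to a shift.

\subsection{Existence of almost rectangular chains}

The auxiliary modes will act on $n_j$ if the number $D_j=(n_j,k_j)$ stays
bounded, that is, if $n_j$ lies in a fixed strip. It is essential that the
exponent in the next statement does not depend on $J$ or on $\Pi$.

\begin{prop}\label{prop:chain}
There is an absolute constant $\kappa\in(0,1)$ with the following property.
Given $C_0\ge1$, there are a compact set $\cK\subset\cU'$ and a set $\cG$ as
in Lemma~$\ref{lem:dich}$ such that, whenever $Y$ is large and all but at
most two $g\in\cG$ satisfy \eqref{eq:dioph}, the lattice $L$ contains a chain
of some scale $R\in[Y^{400},2Y^{400}]$, relative to $\cK$, with
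\[
  \Omega_j\ll R^{-\kappa},\qquad D_j\ll1,\qquad |D_1|\ge C_0,\qquad
  |D_{j+1}|\ge C_0|D_j| .
\]
\end{prop}

\begin{proof}
The directions of the $U_j$ can be varied independently, through the ratios
$|N_{j+1}|/|N_j|$. So, there are three shapes in $\cU'$ for which each $U_j$
is orthogonal to a lattice vector $g_j$, with these $3J$ vectors pairwise
non-parallel. They form $\cG$. For one of the three shapes, all $g_j$ satisfy
\eqref{eq:dioph}, and we work with this one. Here, $V_j$ is a non-zero
multiple of $g_j$, and $(N_j,g_j)=(N_{j+1},g_j)\ne0$. Fix $e_j\in L$ with
$(U_j,e_j)\ne0$.

\emph{Candidates for the vertices.} Let $c$ be the constant of
Lemma~\ref{lem:weyl} in Appendix~\ref{app:weyl}, and put
$G=\lfloor Y^{c/10}\rfloor$. Let $[y]\in L$ arise from $y\in\RR^2$ by rounding
down the coordinates in a fixed basis. For $x\in[Y^{400},2Y^{400}]$ and
$1\le i\le G$, put
\[
   n_j(i)=[xN_j]+[C_1(C_2\,jG+i)N_j]+\xi_j ,
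\]
with constants $C_1,C_2$ and fixed $\xi_j\in L$. As
$(n_j(i),k_j)=(\xi_j,k_j)+O(1)$, uniformly in $C_1$ and $C_2$, a suitable
choice of the $\xi_j$ ensures the conditions on the $D_j$. For
$u=n_{j+1}(i')-n_j(i)$, we have
\[
  (u,g_j)=C_1(N_j,g_j)(C_2G+i'-i)+O(1),\qquad (u,e_j)=x\,(U_j,e_j)+O(G),
\]
where the first error is again uniform in $C_1,C_2$. Choose $C_1$ so large
that a change of exactly one of $i,i'$ changes $(u,g_j)$ by at least $1$.

\emph{Completion to a rectangle.} Put $\vartheta=(u,e_j)/(u,g_j)$, and suppose
that $|\vartheta-l/q|\le G^{-5/2}$ for a reduced fraction with $q\asymp G$.
Then, $v=qe_j-lg_j\in L$ satisfies
\[
  (u,v)=q\,(u,g_j)\,(\vartheta-l/q)\ll G^{-1/2},\qquad
  \frac vx=-\frac qG\,\frac{(U_j,e_j)\,(1+O(1/C_2))}{C_1C_2\,(N_j,g_j)}\,g_j
  +o(1).
\]
Fix the sign of $e_j$, a large $C_2$ and a short interval
$\mathcal I_j\subset(0,\infty)$ such that $q/G\in\mathcal I_j$ places $v/x$
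within $o(1)$ of a short segment of $\RR g_j$ around $V_j$. These segments,
for all three shapes, define $\cK$. The values of $\vartheta$ so admitted form
a union of $\asymp G^2$ disjoint intervals in $\RR/\ZZ$, of total length
$\eta_j\asymp G^{-1/2}$.

We form a graph with $J+1$ layers of $G$ nodes each. Node $i$ of layer $j$ is
joined to node $i'$ of layer $j+1$ if the corresponding $\vartheta$ is
admitted. A path through all layers gives the required chain, with $R=x$ and
$\kappa=c/8000$.

\emph{Pairwise independence.} Let $x$ be uniformly distributed. Consider two
possible edges between the layers $j$ and $j+1$ with exactly one common node.
By Dirichlet's theorem, there is an integer $q_0\ge1$, at most a small
constant times $Y$, such that
\[
   q_0N_j=d+O(Y^{-1/4}),\qquad q_0N_{j+1}=d'+O(Y^{-1/4}),\qquad d,d'\in L .
\]
Then $0<|d'-d|\le Y$, and \eqref{eq:dioph} gives
$Y^{-3}\le|(d'-d,g_j)|\ll Y^{-1/4}$.

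The coordinates of $N_j$ and $N_{j+1}$ are non-zero. So, outside an event of
probability $O(Y^{-1/8})$, the substitution $x\mapsto x+tq_0$ replaces $u$ by
$u+t(d'-d)$, for all integers $1\le t\le Y^{1/8}$. As functions of $t$, the
two numbers $\vartheta$ are then of the type treated in Lemma~\ref{lem:weyl}.
The substitution changes probabilities by $O(Y^{-398})$. Averaging over $t$,
we find that both edges are present with probability
\[
   \eta_j^2+O(G^4Y^{-c})=(1+o(1))\,\eta_j^2 ,
\]
and that each of them is present with probability $(1+o(1))\eta_j$.

\emph{The path.} Since $G\eta_j\to\infty$, the degree of a node in the
bipartite graph between the layers $j$ and $j+1$ deviates from $G\eta_j$ by
$o(G\eta_j)$ in mean square. Hence, there is an $x$ for which, for each $j$,
the absolute deviations add up to $o(G^2\eta_j)$. Suppose that all but $o(G)$
nodes of layer $j$ can be reached from layer $1$. The remaining ones carry
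$o(G^2\eta_j)$ edges to layer $j+1$. These include all edges that arrive at
unreachable nodes of layer $j+1$, so there are only $o(G)$ such nodes. By
induction, a path exists.
\end{proof}

\subsection{Resonances}

We reserve the freedom to translate the chain. Fix a non-zero $h\in L$ that
is neither an axis nor parallel to a shift. Let $i_0$ be twice the number of
triples $(p,\ell,\ell')$ with $p\in S$, $\ell,\ell'\in\ZZ^\Pi$ and
$|\ell|,|\ell'|\le2r$. The translation of all vertices by $ih$, with
$0\le i\le i_0$, preserves the defects and changes the $D_j$ by bounded
amounts. We choose $C_0$ so large that, for all these translates,
\begin{equation}\label{eq:large}
  \bigl|2(n_j,K)+|K|^2-E\bigr|\ge2\quad
  \text{for each shift } K(\ell) \text{ parallel to } k_j ,
\end{equation}
and the numbers
\[
  \varrho_0=1,\qquad\varrho_j=\frac{D_j(D_j-|k_j|^2)}{2|k_j|^2}
  \quad(1\le j\le J+1)
\]
satisfy $\varrho_j\ge2r\varrho_{j-1}$. In particular,
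\begin{equation}\label{eq:lac}
  \Bigl|\sum\ell_i\varrho_i\Bigr|\ge1\quad\text{for } 0<|\ell|\le2r .
\end{equation}
From now on, $\gamma$ is a sufficiently small constant, and $R$ is large in
terms of it. We call the elements of $L\setminus(\Pi\cup S)$ \emph{exterior}.

\begin{lemma}\label{lem:closed}
If a resonant monomial of degree at most $2r$ has at most one exterior
factor, it has none, and its exponent is a relation.
\end{lemma}

\begin{proof}
After conjugation, we may single out a factor $\bar\psi_n$ such that no other
factor is exterior. Let $(\ell^S,\ell)\in\ZZ^S\times\ZZ^\Pi$ count the other
factors, with signs. By (U3), $\ell^S$ is a relation, or $\mathbf e_p$ plus a
relation. A relation contributes $o(1)$ to the divisor.

In the first case, $\langle\ell\rangle=1$, $n=K$ and $||K|^2-E|<2\gamma$. By
Lemma~\ref{lem:aux}(b), $\ell$ is a unit vector, and the claim follows. In
the second case, $\langle\ell\rangle=0$, $n=p+K$ and
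$|2(p,K)+|K|^2-E|<2\gamma$. If $\ell\ne0$, then $K$ is a shift. Either
$|(p,K)|\gg R$, or $p=n_j$ and $K$ is parallel to $k_j$, so that
\eqref{eq:large} applies. Both are impossible, whence $\ell=0$ and $n=p$.
\end{proof}

Resonances with two exterior factors cannot all be excluded, and we need to
describe them. Let $p\in S$, let $\langle\ell\rangle=1$ with $|\ell|\le2r$,
and let $n,n'$ be exterior. We call $(p,\ell,\{n,n'\})$ a \emph{decay} if
\[
  n+n'=p+K,\qquad\bigl||n|^2+|n'|^2-|p|^2-E\bigr|<\gamma ,
\]
and $(p,\ell,n,n')$ a \emph{scattering} if
\[
  n'+K=p+n,\qquad\bigl||n'|^2+E-|p|^2-|n|^2\bigr|<\gamma .
\]
The points $n,n'$ of a decay are its \emph{products}. Each product $x$
satisfies $|x|\ll R$ and
\begin{equation}\label{eq:decay}
   \bigl|2(x-K,x-p)+|K|^2-E\bigr|<\gamma .
\end{equation}
A decay is \emph{isolated} if its products occur in no other decay and in no
scattering. Note that any point occurs in $O(1)$ decays and scatterings.

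\begin{lemma}\label{lem:decay}
There are $O(R)$ decays, and all but $O(1)$ of them are isolated. Moreover,
for one of the translates of the chain, no product $x$ satisfies
\begin{equation}\label{eq:bragg}
   \bigl|2(x,K')+|K'|^2-E'\bigr|<\gamma
\end{equation}
with $\langle\ell'\rangle=0$ and $0<|\ell'|\le2r$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\gamma$. Along a lattice line,
the expression in \eqref{eq:decay} is a quadratic polynomial with leading
coefficient $\gg1$. So, each line contains $O(1)$ solutions, and there are
$O(R)$ decays.

Let $K'$ be a shift and $\nu$ a unit vector orthogonal to it. By the choice
of $\cU'$, we have $|(p,\nu)|\gg R$. If a solution of \eqref{eq:decay} has
the form $x=t\nu+O(1)$, then $t\,(t-(p,\nu))\ll R$. Hence,
\begin{equation}\label{eq:two}
  (x,K')\ll1\quad\Longrightarrow\quad
  x=O(1)\ \text{ or }\ x=(p,\nu)\nu+O(1).
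\end{equation}
In the same way, only $O(1)$ solutions satisfy $(x-p,K')\ll1$.

Suppose that a product $x$ of a decay with data $(p,\ell)$ occurs in another
decay, or in a scattering, with data $(p',\ell')$. If this is a decay with
$p'=p$, then $K-K'$ is a shift, and subtraction of the two inequalities
\eqref{eq:decay} gives $(x-p,K-K')\ll1$. This leaves $O(1)$ points. Otherwise,
$(x,y)$ lies in a given interval of length $O(\gamma)$, where $y=p+K-p'-K'$
for a decay and $y=p'-K'$ for a scattering. As $|y|\gg R$ and $|x|\ll R$, the
point $x$ lies in a given convex set of area $O(\gamma)$. For small $\gamma$,
the lattice points of this set are collinear, which again leaves $O(1)$
points.

For the last claim, it suffices to show that each triple $(p,\ell,\ell')$
admits an exterior solution of \eqref{eq:decay} and \eqref{eq:bragg} for at
most two translates. If there are three, \eqref{eq:two} shows that two of the
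solutions, belonging to $i\ne i'$, differ by a bounded lattice vector $y$,
and $|(y,K')|<\gamma$. Since $K'$ is not an axis, $y=0$ for small $\gamma$.
So, the same $x$ solves \eqref{eq:decay} for $p+ih$ and for $p+i'h$, which
gives $|(x-K,h)|<\gamma$. Together with \eqref{eq:bragg}, this shows that $x$
is bounded. Since $h$ is not an axis, $x=K$ for small $\gamma$. Now,
\eqref{eq:decay} and Lemma~\ref{lem:aux}(b) imply $x\in\Pi$, which is a
contradiction.
\end{proof}

We fix $\gamma$ and this translate, and apply Lemma~\ref{lem:nf}.

\subsection{Choice of the amplitudes}

Write $\rho_i=I_{k_i}$. Let $Z^0(\rho)$ be the part of $Z$ that depends on
$\rho$ only. For $n\notin\Pi$, let $Z^n(\rho)I_n$ be the part that is a
function of $\rho$ times $I_n$. We define the frequencies
\[
  \omega_{k_i}=|k_i|^2+\partial Z^0/\partial\rho_i,\qquad
  \omega_n=|n|^2+Z^n\quad(n\notin\Pi).
\]
From the form of $Z_4$, we get
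\begin{equation}\label{eq:omega}
  \omega_{k_i}=|k_i|^2+2\sum_{i'}\rho_{i'}-\rho_i+\dots,\qquad
  \omega_n=|n|^2+2\sum_{i'}\rho_{i'}+\dots,
\end{equation}
where the dots stand for terms of degree at least $2$ with uniformly bounded
coefficients.

For $p\in S$, the quadratic terms of $\omega_p$ follow from \eqref{eq:Z6}.
They come from the quartic monomials with one index $p$ and two indices in
$\Pi$. Those with non-zero exponent are non-resonant by
Lemma~\ref{lem:closed}. The monomials
$\psi_{k_i}\psi_{k_{i'}}\bar\psi_p\bar\psi_n$ have $|\Omega|\gg R^2$. For
$i\ne i'$, the monomial $\psi_p\psi_{k_i}\bar\psi_{k_{i'}}\bar\psi_n$ has
coefficient $2$ and divisor $\Omega=-2(p-k_{i'},k_i-k_{i'})$, and it
contributes $4\rho_i\rho_{i'}/\Omega$. Here, $|\Omega|\gg R$, unless $p=n_j$
and $\{i,i'\}=\{0,j\}$. In that case, the two contributions add up to
\[
  \Bigl(\frac{2}{D_j-|k_j|^2}-\frac2{D_j}\Bigr)\rho_0\rho_j
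  =\frac{\rho_0\rho_j}{\varrho_j}.
\]
So, up to coefficients $O(1/R)$, the quadratic part of $\omega_{n_j}$ is
$\rho_0\rho_j/\varrho_j$, and that of $\omega_{m_j}$ and $\omega_{m'_j}$ is
zero. For a decay $\fd=(p,\ell,\{n,n'\})$, put
\[
  \Delta_\fd=\omega_p+\sum_i\ell_i\,\omega_{k_i}-\omega_n-\omega_{n'} .
\]

\begin{lemma}\label{lem:tune}
Let $\sigma=R^{-\theta}$. There is a vector $\rho$ with all
$\rho_i\asymp\sigma^2$ such that
\begin{equation}\label{eq:tune}
  \omega_{n_j}+\omega_{m_j}=\omega_{n_{j+1}}+\omega_{m'_j}\qquad(1\le j\le J),
\end{equation}
and such that $|\Delta_\fd|\gg\sigma^2/R$ for all decays, and
$|\Delta_\fd|\gg\sigma^2$ for those that are not isolated.
\end{lemma}

\begin{proof}
Put $\rho_i=\sigma^2\varrho_i\tau_i$. By \eqref{eq:const}, we have
$\Omega_j=o(\sigma^4)$. After division by $\sigma^4$, Eq.~\eqref{eq:tune}
thus reads $\tau_0(\tau_j-\tau_{j+1})=o(1)$, where the right-hand side is a
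polynomial of bounded degree whose coefficients tend to zero. Set
$\tau_0=\tau_1=\tau\in[1,2]$. By the implicit function theorem, there is a
curve of solutions with $\tau_i=\tau+o(1)$ in $C^1[1,2]$.

Along this curve, \eqref{eq:omega} gives
$d\Delta_\fd/d\tau=-\sigma^2\bigl(\sum\ell_i\varrho_i+o(1)\bigr)$, uniformly
in $\fd$. By \eqref{eq:lac}, the set of $\tau$ with
$|\Delta_\fd|<\eta\sigma^2$ has measure $O(\eta)$. The claim now follows from
the two counts in Lemma~\ref{lem:decay}.
\end{proof}

\subsection{The escape time}

We keep this $\rho$, and denote by $\omega_n$ and $\Delta_\fd$ the
corresponding real numbers.

\begin{prop}\label{prop:gen}
If $R$ is large and $\sigma^{1/2}\le\delta\le1$, then
$T_L(\delta,\mu)\ll\delta^{-2}R^{2s}$.
\end{prop}

\begin{proof}
Define $a$ and $T$ by \eqref{eq:a}. Then $R^{-s-1}\ll a\ll R^{-s}$, so
\eqref{eq:const} implies
\begin{equation}\label{eq:sizes}
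   \sigma^{2r+1}\ll a^{b+3}\ll a^6,\qquad aR/\sigma=o(1).
\end{equation}
Let $\psi(0)$ equal $\sqrt{\rho_i}$ at $k_i$, equal $a\beta(0)$ on $S$, and
vanish elsewhere. As $\sigma=o(\delta)$, we have $\|\varphi(0)\|_s\le\delta$.
Suppose, for a contradiction, that $\|\varphi(t)\|_s<\mu\delta$ on $[0,T]$.

Let $w$ be the exterior part of $\psi$, and let $\|\cdot\|$ denote the
$\ell^2$-norm. We work on the maximal initial subinterval of $[0,T]$ on which
\begin{equation}\label{eq:boot}
  \|w\|\le a^b,\qquad|I_{k_i}-\rho_i|\le a^3,\qquad
  |\psi_p|\le2\sqrt{J+2}\,a\quad(p\in S).
\end{equation}
There, $\|w\|_s\ll1$, and interpolation gives
$\|w\|_{\ell^1}\ll\|w\|^{1-1/s}\ll a^3$. In particular,
$\|\psi\|_{\ell^1}\ll\sigma$, so the solution stays in the domain of
Lemma~\ref{lem:nf}, and $\|\mathcal R\|_{\ell^1}\ll a^{b+3}$.

\emph{The modes in $\Pi\cup S$.} By Lemma~\ref{lem:closed}, no monomial of
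$Z$ is linear in $w$. So, $w$ and $\mathcal R$ contribute $O(a^6)$ to the
equations of these modes. The same lemma shows that, for $w=0$, the
polynomial $Z$ depends on $\psi_{k_i}$ only through $I_{k_i}$, that it is even
in the variables $\psi_p$, and that its quadratic terms in them are multiples
of the $I_p$. Hence, $\dot I_{k_i}\ll a^6$ and $I_{k_i}-\rho_i\ll a^4$, and
\begin{equation}\label{eq:inner}
  \ii\dot\psi_{k_i}=\omega_{k_i}\psi_{k_i}+O(\sigma a^2),\qquad
  \ii\dot\psi_p=\omega_p\psi_p+\frac{\partial Z_S}{\partial\bar\psi_p}
  +O(\sigma^2a^3).
\end{equation}
By \eqref{eq:tune}, the functions $a^{-1}e^{\ii\omega_pt}\psi_p$ solve the
model system in the time variable $a^2t$, up to an error $O(\sigma^2)$.
Gronwall's lemma gives
\begin{equation}\label{eq:shadow}
   e^{\ii\omega_pt}\psi_p(t)=a\,\beta_p(a^2t)+O(\sigma^2a).
\end{equation}

\emph{The exterior modes.} Consider the monomials of $Z$ with exactly two
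exterior factors and at most one factor from $S$. If they contain
$\bar w_n\bar w_{n'}$, they have a factor from $S$, by
Lemma~\ref{lem:aux}(c) and the smallness of $\gamma$. This factor cannot be
$\bar\psi_p$, since then $|\Omega|\gg R^2$. So, these monomials belong to
decays, and they add up to
\[
  \Gamma=\sum_\fd\Gamma_\fd,\qquad\Gamma_\fd=C_\fd\,\bar w_n\bar w_{n'} .
\]
Here, $C_\fd\ll\sigma a$, and \eqref{eq:inner} gives
$\dot C_\fd=-\ii(\omega_p+\sum\ell_i\omega_{k_i})C_\fd+O(\sigma a^3)$.

The monomials that contain $w_n\bar w_{n'}$ form Hermitian forms in $w$.
Those with no factor from $S$ give the diagonal terms $Z^n$ and an
off-diagonal operator $\mathcal B$. Those with one factor from $S$ belong to
scatterings, and give an operator $\mathcal S$ of norm $O(\sigma a)$. All
other monomials that involve $w$ have three exterior factors or two factors
from $S$, and we estimate them by Young's inequality. Altogether,
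\begin{equation}\label{eq:outer}
  \ii\dot w_n=\omega_nw_n+(\mathcal Bw)_n+(\mathcal Sw)_n
  +\frac{\partial\Gamma}{\partial\bar w_n}+f_n,\qquad
  \|f\|\ll a^2\|w\|+a^{b+3}.
\end{equation}
By Lemma~\ref{lem:decay}, $(\mathcal Bw)_n=0$ whenever $n$ is a product.

As $\mathcal B$ and $\mathcal S$ are self-adjoint,
$\frac{d}{dt}\|w\|^2=4\IM\Gamma+O(\|w\|\,\|f\|)$. The first term is too large
for Gronwall's lemma on $[0,T]$, and we remove it by passing to
\[
   F=\|w\|^2-4\sum_\fd\frac{\RE\Gamma_\fd}{\Delta_\fd}.
\]
By Lemma~\ref{lem:tune} and \eqref{eq:sizes}, $C_\fd/\Delta_\fd=o(1)$. Since
each point occurs in $O(1)$ decays, $F\asymp\|w\|^2$. With
$y=\mathcal Sw+\partial\Gamma/\partial\bar w$, we find
\[
  \dot\Gamma_\fd=-\ii\Delta_\fd\Gamma_\fd
  +\ii C_\fd(\bar y_n\bar w_{n'}+\bar w_n\bar y_{n'})
  +\ii C_\fd(\bar f_n\bar w_{n'}+\bar w_n\bar f_{n'})
  +O(\sigma a^3|w_nw_{n'}|).
\]
In $\dot F$, the first terms cancel $4\IM\Gamma$. The third and fourth terms
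contribute $O(\|w\|\,\|f\|+a^2\|w\|^2)$.

It remains to treat the second term. If $\fd$ is isolated, then
$y_n=C_\fd\bar w_{n'}$ and $y_{n'}=C_\fd\bar w_n$, with an extra factor $2$ if
$n=n'$. The term is then purely imaginary and does not contribute. The $O(1)$
other decays have $|\Delta_\fd|\gg\sigma^2$, and they contribute
$O(\sigma^{-2}(\sigma a)^2\|w\|^2)$. Hence,
\[
   |\dot F|\ll a^2F+a^{b+3}\sqrt F ,\qquad F(0)=0,
\]
which gives $\|w\|\ll a^{b+1}$ for $t\le T$.

All bounds in \eqref{eq:boot} have been improved, so they hold on $[0,T]$.
Now, \eqref{eq:shadow} gives $|\psi_{n_{J+1}}(T)|\ge a/2$, and
\eqref{eq:goal} is the desired contradiction.
\end{proof}

We can now combine the two cases.

\begin{theorem}\label{thm:main}
For every $s>1$, there is an exponent $\alpha=\alpha(s)$ with the following
property. For every planar lattice $L$ and every $\mu\ge2$, there is a
constant $C$ such that
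\[
   T_L(\delta,\mu)\le C\,\delta^{-\alpha}\qquad\text{for all } 0<\delta\le1 .
\]
\end{theorem}

\begin{proof}
Put $q=3s+9$ and $Y_0=Y_*\,\delta^{-2/\theta}$, with a large constant $Y_*$.
If $L$ is not rational, pass to a sublattice as above, and apply
Lemma~\ref{lem:dich} to the set $\cG$ of Proposition~\ref{prop:chain}.

If $L$ is rational, or if alternative (ii) holds, Proposition~\ref{prop:rat}
applies with $R\in[Y_0^3,2Y_0^3]$. Otherwise, Proposition~\ref{prop:chain}
gives a chain with $Y_0\le R\le2Y_0^{400q}$. Then
$\sigma^{1/2}=R^{-\theta/2}\le\delta$, and Proposition~\ref{prop:gen} applies.
In both cases, $T_L(\delta,\mu)\ll\delta^{-2}Y_0^{800qs}$, so we may take
$\alpha=2+1600\,qs/\theta$.
\end{proof}

The frequency lattice of a flat torus of higher dimension contains a planar
lattice. Taking $\mu$ large in terms of $\delta$, we obtain the following
consequence.

\begin{coro}
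On every flat torus of dimension at least two, and for all $s>1$, $\delta>0$
and $A>0$, Eq.~\eqref{eq:nls} has a global smooth solution with
$\|\varphi(0)\|_s\le\delta$ and $\|\varphi(T)\|_s\ge A$ for some $T>0$. \qed
\end{coro}

\begin{remark}
Our exponent satisfies $\alpha(s)=O(s^2)$ as $s\to\infty$, and we have not
tried to optimise it. Since it grows with $s$, Theorem~\ref{thm:main} does
not decide whether the exceptional data in \cite{BC} are needed when the
exponent of the time is fixed and $s$ is very large. Nor does it give a single
solution with unbounded norm.
\end{remark}

\appendix

\section{An equidistribution estimate}\label{app:weyl}

We use Weyl's inequality in the following form; see \cite[Prop.~4.3]{GT},
where it is stated in the binomial basis. For each $D$, there is a constant
$C_D$ with this property. If $0<\eta<\frac12$, and a real polynomial
$f(t)=\sum_{m\le D}a_mt^m$ satisfies
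$|\sum_{t=1}^Ie^{2\pi\ii f(t)}|\ge\eta I$, then there is an integer
$1\le q\le\eta^{-C_D}$ such that $qa_m$ is within $\eta^{-C_D}I^{-m}$ of an
integer for $1\le m\le D$.

\begin{lemma}\label{lem:weyl}
There is an absolute constant $0<c\le\frac18$ with the following property.
Suppose that $|x|,|x'|\asymp Y^{400}$ and $x_1\ll Y$, and that
\[
  1\le|y|,|y'|\le Y,\qquad|y-y'|\ge1,\qquad Y^{-3}\le|y_1|\ll Y^{-1/4}.
\]
Then, the points
$\bigl(\frac{x+x_1t}{y+y_1t},\frac{x'+x_1t}{y'+y_1t}\bigr)$ with integers
$1\le t\le Y^{1/8}$ have discrepancy $O(Y^{-c})$ in $(\RR/\ZZ)^2$.
\end{lemma}

\begin{proof}
Put $z=-y_1/y$ and $z'=-y_1/y'$. Then, $Y^{-4}\le|z|,|z'|\ll Y^{-1/4}$ and
$|z-z'|\ge Y^{-5}$. Let $f$ be the combination of the two fractions with
integer coefficients $(h,h')\ne(0,0)$ of size at most $Y^{1/4}$. For $m\ge1$,
its Taylor coefficients are
\[
   a_m=h\zeta z^m+h'\zeta'z'^m,\qquad\zeta=\frac{x+x_1/z}{y},\qquad
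   Y^{399}\ll|\zeta|\ll Y^{400},
\]
with $\zeta'$ defined analogously. Truncation at the degree $D=3300$ changes
$f(t)$ by $O(1/Y)$.

By symmetry, we may assume that $h\ne0$, and that $h'=0$ or $|z'|\le|z|$. Let
$m$ be minimal with $Y^{400}|z|^m\le Y^{-1}$. Then, $101\le m<D$ and
$Y^{400}|z|^m\ge Y^{-5}$. We get $a_m,a_{m+1}\ll Y^{-3/4}$, while
\[
   |a_{m+1}-z'a_m|=|h\zeta z^m(z-z')|\gg Y^{-11}.
\]
So, for one of these two coefficients and all $q\le Y^{1/2}$, the product
with $q$ has distance $\gg Y^{-11}$ from $\ZZ$. With
$I=\lfloor Y^{1/8}\rfloor$, we have $Y^{1/2}I^{-m}\ll Y^{-12}$. Weyl's
inequality thus bounds the exponential sum of $f$ by $O(IY^{-1/(2C_D)})$. The
claim follows from the Erd\H{o}s--Tur\'an--Koksma inequality.
\end{proof}

\section{Transfer in the model system}\label{app:model}

Here, we prove Proposition~\ref{prop:model}. As in \cite{CKSTT}, the solution
follows a sequence of heteroclinic orbits, but the system is a different one.

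The first term of $Z_S$ only rotates all phases, and we drop it. Write
$x_j,y_j,z_j$ for the variables at $n_j,m_j,m'_j$. With the convention that
terms with undefined variables are absent, the equations are
\begin{align*}
 \ii\dot x_j&=-|x_j|^2x_j+2\bar y_jz_jx_{j+1}+2y_{j-1}\bar z_{j-1}x_{j-1},\\
 \ii\dot y_j&=-|y_j|^2y_j+2\bar x_jz_jx_{j+1},\qquad
 \ii\dot z_j=-|z_j|^2z_j+2x_jy_j\bar x_{j+1}.
\end{align*}
Put $A_j=|y_j|^2$, $B_j=|z_j|^2$ and $W_j=x_jy_j\bar x_{j+1}\bar z_j$, so that
$\dot B_j=-\dot A_j=4\IM W_j$. For small $\eps>0$, we start with
\[
  |x_1|^2=|x_2|^2=A_1=\tfrac12,\qquad B_1=\tfrac12+\eps^2,\qquad
  \arg W_1=\tfrac{2\pi}3,
\]
and with $x_{j+1}=0$, $y_j=1$, $z_j=\eps$ for $j\ge2$. The total mass is at
most $J+2$. With $A_0=0$ and $B_{J+1}=\eps^2$, we have at all times
\[
  A_j+B_j=1+\eps^2,\qquad|x_j|^2=A_j-A_{j-1},\qquad|x_{j+1}|^2=B_j-B_{j+1}
  \qquad(1\le j\le J).
\]
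In particular, $A_j$ increases and $B_j$ decreases with $j$, and
$|W_j|\le A_jB_j$. Whenever the indices make sense, it follows that
\begin{equation}\label{eq:crude}
  |\dot A_j|\le5A_j,\quad|\dot B_j|\le5B_j,\quad
  \dot A_j\ll A_j\sqrt{A_{j+1}},\quad\dot B_j\ll B_j\sqrt{B_{j-1}} .
\end{equation}

Differentiation of $W_j$ gives
\begin{align*}
 \dot W_j={}&\ii\,\bigl(2A_j-2B_j-A_{j-1}+B_{j+1}\bigr)W_j
   +O\bigl(A_{j-1}B_j+A_jB_{j+1}\sqrt{B_j}\,\bigr)\\
 &+2\ii\Bigl(|x_j|^2A_j\bigl(B_j+|x_{j+1}|^2\bigr)
   -\bigl(|x_j|^2+A_j\bigr)B_j|x_{j+1}|^2\Bigr).
\end{align*}
We draw two conclusions. First, put $h_j=2A_jB_j+4\RE W_j$,
$E_j=A_{j-1}B_j+A_jB_{j+1}$ and $\lambda=\sqrt{12}$. The real part of the
formula gives $\dot h_j\ll E_j$. Moreover,
$\dot B_j^2=16|W_j|^2-(h_j-2A_jB_j)^2$ and
$|W_j|^2=(A_jB_j)^2+O(A_jB_jE_j)$. Thus,
\begin{equation}\label{eq:speed}
   \dot h_j\ll E_j,\qquad|\dot B_j|=\lambda A_jB_j+O(E_j+|h_j|).
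\end{equation}
Second, let $A_{j-1},B_j\le c_0$. Since $2|W_j|\le B_j+|x_{j+1}|^2$, the
imaginary part of the formula gives $\IM\dot W_j\ge(1-O(\sqrt{c_0}\,))B_j$.
So, there is a constant $c_0>0$ such that
\begin{equation}\label{eq:convex}
   A_{j-1},B_j\le c_0\quad\Longrightarrow\quad\ddot B_j\ge B_j .
\end{equation}

We prove the following statement by induction on $j\le J$. \emph{For every
$\chi>0$ and all sufficiently small $\eps$, there is a time at which
$A_j=\frac12$, $\dot B_j>0$ and $A_{j-1},B_{j+1}\le\eps^{2-\chi}$.} For $j=1$,
it holds at time $0$. For $j=J$, it gives $|x_{J+1}|^2=\frac12$, as required.

Assume the statement for some $j<J$ and a small $\chi$. We move the origin of
time to the moment in question, and put $\eta=\eps^{2-\chi}$ and
$\Lambda=\log(1/\eps)$. At this moment, $W_i\ll\eta$ for $i\ne j$, and the
Hamiltonian equals $-J/2+4\RE W_j+O(\eta)$. Comparison with its initial value
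shows $h_j(0)\ll\eta$. Clearly, $h_{j+1}(0)\ll\eta$ as well.

\emph{Step 1.} Define $t_1$ by $e^{-\lambda t_1}=\eps^{2-2\chi}$. On
$[0,t_1]$, assume provisionally that
$\frac14\le e^{\lambda t}A_j\le2$ and
$B_{j+1}\le\eps^{-\chi/2}\eta e^{\lambda t}$. Then $\sqrt{A_j}$ and
$\sqrt{B_{j+1}}$ have bounded integrals, so \eqref{eq:crude} gives
$A_{j-1},B_{j+2}\ll\eta$. With
$m(t)=\eta+\sup_{t'\le t}e^{-\lambda t'}B_{j+1}(t')$, we get
$E_j,E_{j+1}\ll m$ and $h_j,h_{j+1}\ll(1+t)m$. By \eqref{eq:speed},
\[
  m(t)\le2\eta+O\Bigl(\int_0^t(1+t')\,e^{-\lambda t'}m(t')\,dt'\Bigr),
\]
whence $m\ll\eta$.

The error in \eqref{eq:speed} is now $o(A_j)$, so $\dot B_j$ remains positive
and $\dot A_j=-\lambda A_j(1-A_j)+O((1+t)\eta)$. As $A(1-A)$ increases on
$[0,\frac12]$, it follows that $A_j=(1+e^{\lambda t})^{-1}+O((1+t)^2\eta)$.
This improves the provisional bounds. All these estimates therefore hold on
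$[0,t_1]$.

\emph{Step 2.} There is a $t_2=O(1)$ such that \eqref{eq:convex} applies to
$B=B_{j+1}$ on $[t_2,t_1]$. With $\tau=2\chi\Lambda$ and $B\ge\eps^2$, we
obtain
\[
   B(t_2)+B(t_2+2\tau)\ge2B(t_2+\tau)\cosh\tau\ge\eps^{2-2\chi}.
\]
Since $B(t_2)\ll\eta$, we have $B\ge\frac12\eps^{2-2\chi}$ and $\dot B>0$ at
the time $t_2+2\tau$. From there to $t_1$, Eq.~\eqref{eq:speed} gives
$\dot B=(\lambda+o(1))B$. As $4\lambda<14$, we arrive at
$B(t_1)\ge\eps^{14\chi}$ and $\dot B(t_1)>0$.

\emph{Step 3.} On $[t_1,t_1+10\chi\Lambda]$, Eq.~\eqref{eq:crude} gives
$A_j,B_{j+2}\ll\eps^{2-52\chi}$. So, $A_j$, $B_{j+2}$, $E_{j+1}$ and
$|h_{j+1}|$ are at most $\eps^{2-53\chi}=o(\eps^{14\chi})$ there. By
\eqref{eq:speed}, $\dot B\ge\frac32B$ as long as $A_{j+1}\ge\frac12$. Hence,
$A_{j+1}$ reaches $\frac12$ within this interval. This is the statement for
$j+1$, with $53\chi$ in place of $\chi$. As $\chi$ was arbitrarily small, the
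induction is complete. \qed

\end{document}
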